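# Neck pinches and wall-crossing for Lagrangian mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Lagrangian mean curvature flow in Calabi–Yau $m$-folds, $m\ge3$, without symmetry. We prove that tangent flows given by special Lagrangian unions of transverse planes are unique, and that Lawlor neck pinches occur stably in every Calabi–Yau $m$-fold. We then establish the Thomas–Yau–Joyce picture near a wall of stability. After at most two surgeries, the flow of a connected sum converges to a special Lagrangian if the sum is stable, and to its two factors otherwise.

## 1. Introduction

Throughout, $m\ge3$ and $(X,g,J,\omega,\Omega)$ is a Calabi–Yau $m$-fold. Lagrangians are immersed and graded: $\Omega|_L=e^{i\theta}d\mu$ with $\theta$ real. Thus $H=J\nabla\theta$, and $\partial_t\theta=\Delta\theta$ along the flow.

Thomas and Yau [TY] conjectured that the flow deforms suitably stable Lagrangians to special Lagrangians. Joyce's refinement [J2] uses two basic surgeries: a Lawlor neck pinches to a double point, and a double point opens into a Joyce–Lee–Tsui expander. Begley–Moore [BM] and Ghosh [G] constructed the second surgery for a short time. We analyse the first, and show that near a wall the two together make the flow converge as predicted.

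### Previous results

For $m=2$, Lotay–Schulze–Székelyhidi [LSS] proved uniqueness of two-plane tangent flows and continued the flow past them. Székelyhidi [Sz] constructed stable neck pinches, and asked whether his flows converge once the neck is reopened. Lotay–Oliveira [LO] proved versions of the conjectures under circle symmetry.

For $m\ge3$, less was known.

- Li–Székelyhidi [LS] proved uniqueness of tangent flows for integrable cones with *connected* link. For two planes and exact flows in $\mathbb C^m$, they found a Lawlor neck along *some* blow-up sequence. Chang–Qiu–Zhang [CQZ] extended this to rational flows. Uniqueness of the two-plane tangent flow was left open [CQZ, Remark 1.3].
- Finite-time neck pinches were constructed in $\mathbb C^m$ under cohomogeneity-one symmetry [Wo, SS].
- Special Lagrangian connected sums exist on one side of a wall [J1, Le]. Su–Tsai–Wood [STW] constructed particular infinite-time pinches on a wall in flat tori.

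### New results

Call $L$ *rational* if the symplectic areas of discs with boundary on $L$ lie in a discrete subgroup of $\mathbb R$. A graded flow preserves these areas.

**Theorem A.** *Let $L_t$, $t<T$, be a flow of closed rational Lagrangians in $X$. Suppose one sequence of parabolic rescalings about $(x_0,T)$ converges to a static multiplicity-one union $P$ of pairwise transverse planes $P_1,\dots,P_k$, with $\theta$ tending to the same constant $\theta_0$ on all of them. Put*
$$\sigma(t)=\sqrt{T-t}\,|\log(T-t)|^{-1/(m-2)}.$$
*Then the following hold near $(x_0,T)$.*

*(a) $P$ is the only tangent flow. The $L_t$ converge, smoothly away from $x_0$, to a union of $k$ Lagrangian $C^1$ discs tangent to the $P_j$.*

*(b) At parabolic distance $r$ from $(x_0,T)$, $|\theta-\theta_0|\le C|\log r|^{-2/(m-2)}$. Outside $B_{C\sigma(t)}(x_0)$, $L_t$ consists of $k$ graphs over the $P_j$.*

*(c) If the curvature is unbounded near $(x_0,T)$, then $\sup_{L_t}|A|\ge c/\sigma(t)$.*

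*(d) If in addition $k=2$, there are $x(t)$ and $\varepsilon(t)>0$ with $\varepsilon(t)+|x(t)-x_0|\le C\sigma(t)$ such that $\varepsilon(t)^{-1}(L_t-x(t))$ converges locally smoothly, as $t\uparrow T$, to a Lawlor neck asymptotic to $P$.*

We call a singularity with properties (a)–(d) a *Lawlor neck pinch*.

For $\phi\in(0,\pi)^m$ let $\Pi_\phi=\operatorname{diag}(e^{i\phi_j})\mathbb R^m$. A *Lawlor pair* is a pair of planes $SU(m)$-equivalent to $(\mathbb R^m,\Pi_\phi)$ with $\sum\phi_j=\pi$. When $m=3$, every transverse pair of phase $0$ is a Lawlor pair in one of its two orders.

**Theorem B.** *Fix $\phi$ with $\sum\phi_j=\pi$, and let $\phi'$ be sufficiently close to $\phi$ with $\vartheta=\sum\phi_j'-\pi>0$. Let $N\subset X$ be a closed Lagrangian with a double point where, in a unitary frame, the sheets are tangent to $\mathbb R^m$ and $\Pi_{\phi'}$ and have angles $0$ and $\vartheta$. Let $N^\varepsilon$ be obtained by gluing in a Lawlor neck of small size $\varepsilon$, as in §6.*

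*Then the flow of every Lagrangian sufficiently $C^1$-close to $N^\varepsilon$ becomes singular in finite time, and its only singularity at that time is a Lawlor neck pinch. Such $N$ exist in every $X$.*

So neck pinches occur for an open set of initial data in every dimension $m\ge3$, as predicted in [J2, Conjecture 3.16].

For the last theorem, let $(X,\omega,J_0,\Omega_0)$ be compact. Let $N_1,N_2$ be closed, connected, embedded special Lagrangians of phase $0$ that meet at exactly one point, in a Lawlor pair. A *$\delta$-sum* is a Lagrangian that is $\delta$-close, in a scale-invariant $C^1$ sense, to $N_1\#N_2$ with a Lawlor neck of any size at most $\delta$ (see §7).

For a nearby Calabi–Yau structure $(\omega,J,\Omega)$, put $Z_j=\int_{N_j}\Omega$ and $\theta_j=\arg Z_j$. The sum is *stable* if $\theta_1>\theta_2$. Let $N_j'$ be the special Lagrangian near $N_j$ for this structure that has the same flux as the initial data.

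**Theorem C.** *There is $\delta>0$ such that, for $(J,\Omega)$ sufficiently $C^\infty$-close to $(J_0,\Omega_0)$, the flow of any $\delta$-sum $L_0$ does exactly one of the following.*

1. *It exists for all time and converges smoothly and exponentially to an embedded special Lagrangian. In this case $\theta_1>\theta_2$.*
2. *It exists for all time and converges to $N_1'\cup N_2'$. In this case $\theta_1=\theta_2$.*
3. *It splits into two components at a single finite-time Lawlor neck pinch. These flow for all later time and converge smoothly to $N_1'$ and $N_2'$.*

*Moreover:*

*(a) Case 1 holds if $\operatorname{Vol}(L_0)\le|Z_1|+|Z_2|$, or if $\theta_1,\theta_2$ do not both lie in $(\inf_{L_0}\theta,\sup_{L_0}\theta)$.*

*(b) Suppose $\theta_1>\theta_2$ and case 3 occurs. If the double point is opened by Ghosh's flow at any sufficiently late time, the new flow is as in case 1. The same holds for Ghosh's flow out of $N_1'\cup N_2'$.*

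The conditions in (a) are those of [TY, Conjecture 7.3] for the decomposition $N_1\#N_2$. Theorem C is a local result near the wall. In (b) the surgery time is freely chosen, rather than set by Joyce's Floer-theoretic rule.

### Method

The difficulty is that the two sheets of a neck can carry different angles over arbitrarily many scales, while their tangent planes might drift. We show that an angle difference $w$ dissipates energy $cw^{(m+2)/2}$ at each scale. This Łojasiewicz inequality confines the non-graphical part of the flow to a thin spacetime region. We then treat that region as a source term in a linear equation and show that its total effect is summable. The argument needs no model for the flow inside the region.

Comparing angles through the Liouville form is an idea of Neves [N1], developed in [LSS, LS]. That widening a neck should force a pinch comes from [N2, Sz].

## 2. Almost special flows

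Write $B_r\subset\mathbb C^m$ and $Q_r=B_r\times[-r^2,0)$. The set $L\cap U$ means the preimage of $U$ under the immersion, and $\mu_t$ is the area measure of $L_t$.

Fix $E$. A *$\delta$-flow* in a ball is a smooth proper Lagrangian mean curvature flow such that:

- the Calabi–Yau structure is $\delta$-close to the standard one in the scale-invariant $C^{\lfloor1/\delta\rfloor}$ norm;
- $|\theta|\le\delta$;
- $\mu_t(B_s(x))\le Es^m$ for all subballs.

It is *rational* if the periods on $L_t$ of a primitive $\lambda$ of $\omega$ lie in $a\mathbb Z$ for a fixed $a\ge1$. Exact flows are rational. These properties survive restriction and magnification.

We always take $\delta$ small. Constants depend on $m$, $E$ and the planes $P$, locally uniformly in $P$.

We use the following local form of Huisken's formula [H]. Let $\Phi$ be the backward Gaussian centred at $(y,t_0)$, formed with the Riemannian distance. Let $\chi$ be a cutoff for $B_r(y)$ that equals $1$ on $B_{r/2}(y)$. If $|\theta-c|\le w$ on $B_r(y)$ and $0<t_0-t\le r^2$, then
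$$\frac d{dt}\int(\theta-c)^2\chi^2\Phi\,d\mu_t+2\int|\nabla\theta|^2\chi^2\Phi\,d\mu_t\le \frac{Cw^2}{r^2}.\tag{1}$$
The right side accounts for the cutoff and the ambient curvature. Smallness of $\theta$ is not needed here.

**Lemma 1 (slow motion).** *Consider a $\delta$-flow on $B_{2s}\times[t_1,t_2]$ with $\operatorname{osc}\theta\le w$. Put $\tau=t_2-t_1$ and $D=\int_{t_1}^{t_2}\int_{B_s}|\nabla\theta|^2$. If $\chi\in C^2_c(B_s)$ and $|\chi|+s|D\chi|+s^2|D^2\chi|\le1$, then*
$$s^{-m}|\mu_{t_2}(\chi)-\mu_{t_1}(\chi)|\le C\min\Big\{w\big(1+\tfrac{\tau}{s^2}\big),\ s^{-m}D+(\tau s^{-m-2}D)^{1/2}\Big\}.$$

*Proof.* We have $\frac d{dt}\mu_t(\chi)=\int\langle\bar\nabla\chi,H\rangle-\chi|H|^2$. Cauchy–Schwarz gives the second bound.

For the first, let $c$ be a value of $\theta$ and let $\psi$ be a cutoff. Then
$$\frac d{dt}\int(\theta-c)^2\psi^2\le-\int|\nabla\theta|^2\psi^2+C\int(\theta-c)^2|\bar\nabla\psi|^2,$$
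so $D\le Cw^2(s^m+\tau s^{m-2})$. With $V=-J\bar\nabla\chi$, the divergence theorem gives
$$\int\langle\bar\nabla\chi,H\rangle=\int\langle V,\nabla\theta\rangle=-\int(\theta-c)\big(\operatorname{div}_LV+\langle V,H\rangle\big).$$
The time integral of this is at most $Cw(\tau s^{m-2}+D)$ in absolute value. ∎

In particular $\mu_t$ has a limit at the final time, even if that time is singular. Lemma 1 applies to this limit too.

**Lemma 2.** *There is $\eta_1>0$ with the following properties.*

*(a) Suppose $L$ is an $\eta_1$-flow on $Q_s$ and $\mu_0$ has area ratios at most $1+\eta_1$ in all subballs of $B_s$. Then the flow is smooth on $\overline{Q_{s/2}}$, with scale-invariant bounds on $A$ and its derivatives.*

*(b) Let $L^i$ be $\delta_i$-flows on $[a,b)$ with $\delta_i\to0$. If $\mu^i_{t_i}\to\mu$ for some $t_i\in[a,b]$, then $\mu^i_t\to\mu$ for all $t\in[a,b]$. On any open set where $\mu$ has area ratios at most $1+\eta_1$ in small balls, $\mu$ is a smooth embedded special Lagrangian, and the convergence is locally smooth for $t\in(a,b]$.*

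*Proof.* The first bound of Lemma 1 gives the convergence of measures. It also transfers an upper bound on localized Gaussian areas, at a small fixed scale, from one time to all the others. Huisken's monotonicity and White's regularity theorem [Wh] give the rest. ∎

**Lemma 3** (cf. [N1, §7]). *Let $L$ be a slice of a $\delta$-flow in $B_{4s}$, with $L\cap B_s$ connected. Any two points of $L\cap B_s$ are joined in $L\cap B_{4s}$ by a path of length at most $Cs$.*

*Proof.* Let $U$ be an intrinsic ball of radius $r\le s$ centred in $B_s$. The form $\operatorname{Re}\Omega$ is closed, and it is at least $\frac12d\mu$ on $L$. Filling $\partial U$ by the isoperimetric inequality therefore gives $|U|\le C|\partial U|^{m/(m-1)}$. Integrating, $|U|\ge cr^m$. So boundedly many intrinsic balls of radius $s$ cover $L\cap B_s$, and we chain them together. ∎

## 3. The main estimate

Let $P=P_1\cup\dots\cup P_k$ be a union of pairwise transverse special Lagrangian planes of phase $0$. Define
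$$d(\mu;x,s)=\sup\Big\{\Big|s^{-m}\!\int\chi\big(\tfrac{y-x}s\big)d\mu(y)-\int_P\chi\Big|:\ \chi\in C_c^2(B_3),\ \|\chi\|_{C^2}\le1\Big\},$$
and put $d(\mu;s)=d(\mu;0,s)$.

Let $\kappa=\kappa(m)$ be the small constant chosen in Step 4 below. By Lemma 2(b) and compactness, there are $\eta_0,\delta_0>0$ with the following property.

**(G)** Suppose $L$ is a $\delta_0$-flow on $Q_{10}$, $s\le1$, $t\in[-1,0]$, and $d(\mu_t;s)\le2\eta_0$. Then on $\{s/4\le|x|\le5s/2\}\times[t-s^2,t]$ the flow consists of one graph over each $P_j$, of scale-invariant $C^4$ norm at most $\kappa$.

We will decrease $\delta_0$ as needed.

**Proposition 4.** *There are constants $C,R$ with the following property. Let $L$ be a rational $\delta$-flow on $Q_{10}$, $\delta\le\delta_0$, with $L_t\cap B_1$ connected for some $t\in[-1,0)$. Suppose $0\le\varepsilon\le1/R$ and*
$$d(\mu_0;s)\le\eta_0\quad\text{for }\varepsilon<s\le1.\tag{2}$$
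*Put $q=m-\frac32$ and $\ell(r)=\big(\delta^{-(m-2)/2}+\log\frac1r\big)^{-1/(m-2)}$. Then:*

*(i) $\operatorname{osc}_{Q_{10r}}\theta\le C(\varepsilon^2/r^2+\ell(r)^2)$ for $r\le1$.*

*(ii) Let $\varrho(t)^2=C(\varepsilon^2+|t|\ell(\sqrt{|t|})^2)$. For $t\in[-1,0]$, the part of $L_t$ in $\{\varrho(t)<|x|\le 1\}$ consists of graphs $f_j$ over the $P_j$, with the bounds in* (G).

*(iii) At $t=0$, for $R\varepsilon<|x|\le\frac12$,*
$$|x||D^2f_j|\le C\big(e_0|x|^{1/2}+(\varepsilon/|x|)^q+\ell(|x|)^q\big).$$
*Here $e_0\le C$, and $e_0\to0$ as $\delta+\varepsilon+d(\mu_0;1)\to0$.*

*Proof.* Write $w(r)=\operatorname{osc}_{Q_{10r}}\theta$.

**Step 1: graphicality backward in time.** By Lemma 1,
$$d(\mu_t;s)\le d(\mu_0;s)+Cw\big(\max\{s,\sqrt{|t|}\}\big)(1+|t|/s^2).$$
Hence, for a constant $K$ and all $t\in[-1,0]$,
$$d(\mu_t;s)\le2\eta_0\quad\text{if }\varepsilon<s\le1\text{ and }s^2\ge K|t|\,w(\sqrt{|t|}).\tag{3}$$
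In particular $L_t$ is transverse to $\partial B_1$. So $L_t\cap B_1$ is connected for all $t\in[-1,0)$.

**Step 2: a Łojasiewicz inequality.** For a small constant $\gamma$, put
$$D(r)=r^{-m}\int_{-r^2}^{-\gamma^2r^2}\!\!\int_{L_t\cap B_{3r}}|\nabla\theta|^2.$$
We claim that there are $\zeta,\gamma,c>0$ such that, whenever $r\le 1$ and $\zeta^2r^2w(r)>\varepsilon^2$,
$$w(\gamma r)\le\tfrac12w(r)\qquad\text{or}\qquad D(r)\ge c\,w(r)^{(m+2)/2}.\tag{4}$$

We choose small constants in the order $\tau$, then $\zeta$, then $\gamma$ and $\nu$, with $200\gamma^2\le\tau\le\frac18$. Rescale so that $r=1$, and put $w=w(1)$ and $s=\zeta\sqrt w>\varepsilon$. Assume $D=D(1)\le\nu^2s^{m+2}$. We must prove the first alternative in (4).

*Graphicality down to scale $s$.* Use the first bound of Lemma 1 on $[-\gamma^2,0]$ and the second on $[-1,-\gamma^2]$. For $s\le s'\le1$ and $t\in[-1,0]$ this gives
$$d(\mu_t;s')\le\eta_0+C(\delta+\gamma^2/\zeta^2+\nu)\le2\eta_0.$$
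So (G) applies at all these scales, and $L_t\cap B_{2s}$ is connected. We use coordinates $x\in P_j$ on the $j$th sheet.

*The angle is almost constant on each sheet.* Let $I=[-2\tau,-\tau]$ and $G(s',t)=\sup_{|x|=s'}|\nabla\theta|$. For $t\in I$, interior estimates for the heat equation give
$$G(s',t)^2\le Cs'^{-m-2}\int_{t-s'^2/2}^t\int_{B_3}|\nabla\theta|^2.$$
Thus $\|G(s',\cdot)\|_{L^2(I)}\le Cs'^{-m/2}\sqrt D$. Put $h(t)=sG(s,t)+\int_s^1G(s',t)\,ds'$. Since $m\ge3$,
$$\|h\|_{L^2(I)}\le Cs^{1-m/2}\sqrt D\le Cs^2.$$
On $\{|x|=1\}\times I$ we also have $|\nabla\theta|+|\partial_t\theta|\le C\sqrt D\le Cs^2$. Integrating radially, we find values $c_j$ of $\theta$ such that, on the $j$th sheet,
$$|\theta-c_j|\le C(h(t)+s^2)\qquad(s\le|x|\le1,\ t\in I).\tag{5}$$

*The constants $c_j$ almost agree.* Let $y_j(t)$ be the point of the $j$th sheet over a fixed point of $P_j$ of norm $s$. Then $s|\dot y_j|\le Ch$. Choose the primitive $\lambda$ with $|\lambda|\le C|x|$. Let $b(t)$ be its integral along a smoothly varying path in $L_t$ from $y_1(t)$ to $y_j(t)$. Since $\omega(H,\cdot)|_{L_t}=-d\theta$,
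$$b'(t)=\theta(y_1)-\theta(y_j)+\lambda(\dot y_j)-\lambda(\dot y_1)=c_1-c_j+O(h+s^2).$$
By Lemma 3 and rationality, $b(t)$ lies within $Cs^2<\frac12$ of $a\mathbb Z$. Being continuous, $b$ therefore varies by at most $Cs^2$. Integrating over $I$ gives $|c_1-c_j|\le C_\tau s^2$.

*Conclusion.* Pick $t_1\in I$ with $h(t_1)\le C_\tau s^2$. By (5) and the area bound in $B_{2s}$,
$$\int_{L_{t_1}\cap B_1}(\theta-c_1)^2\le C_\tau s^4+Cw^2s^m\le C_\tau\zeta^3w^2.$$
Apply (1) from time $t_1$, with radius $\frac12$, centred at any point of the flow in $Q_{10\gamma}$. At that point,
$$(\theta-c_1)^2\le C_\tau\zeta^3w^2+C\tau w^2\le w^2/16.$$
This proves (4).

**Step 3: decay of the angle.** Let $w_n=w(\gamma^n)$. Formula (1), centred at $(0,0)$, gives
$$\sum_{n\ge n_0}D(\gamma^n)\le Cw_{n_0}^2.$$
The condition $\zeta^2\gamma^{2n}w_n>\varepsilon^2$ holds on an initial segment of indices. Among these, consider the indices with $w_n\in(v/2,v]$, for a given $v$. All but the last satisfy the second alternative in (4). So there are at most $1+Cv^{-(m-2)/2}$ of them.

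Summing over dyadic $v$ gives $w_n\le C(n+1)^{-2/(m-2)}$ on the initial segment. Also $w_n\le2\delta$. Beyond the segment, $w_n\le\varepsilon^2\zeta^{-2}\gamma^{-2n}$. This proves (i), and then (3) gives (ii).

Choose $R$ large and $\delta_0$ small so that $2\varrho(-r^2)<r/2$ whenever $R\varepsilon\le r\le1$.

**Step 4: drift of the sheets.** We use a Campanato iteration. Each $f=f_j$ solves $f_t=a^{kl}f_{kl}+\mathbf b$, where $|a-I|\le C_m\kappa$ and $|\mathbf b|\le C\delta$. Put $\tilde f=\chi(|x|/\varrho(t))f$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Since $|\varrho\varrho'|\le C$,
$$|\tilde f_t-\Delta\tilde f|\le C_m\kappa|D^2\tilde f|+C\delta+C\varrho^{-1}1_{\{|x|\le2\varrho\}}.\tag{6}$$

Let $p=2m/(2m-1)$, so that $m/p-1=q$. Let $\|\cdot\|_r$ be the averaged $L^p$ norm on the cylinder $\{|x|<r\}\times(-r^2,0)$ in $P_j\times\mathbb R$, and put
$$F(r)=r\,\big\||D^2\tilde f|+|\tilde f_t|\big\|_r .$$
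For the last term of (6) we have
$$r\,\big\|\varrho^{-1}1_{\{|x|\le2\varrho\}}\big\|_r\le C\big(\varrho(-r^2)/r\big)^q.$$

On the cylinder, write $\tilde f$ as a caloric function plus the heat potential of $\tilde f_t-\Delta\tilde f$. Use interior estimates for the first and the parabolic Calderón–Zygmund inequality for the second. For $\xi\le\frac12$ this gives
$$F(\xi r)\le(C_m\xi+C_{m,\xi}\kappa)F(r)+C_\xi\big(\delta r+(\varepsilon/r)^q+\ell(r)^q\big).$$
Fix $\xi$ and then $\kappa$, depending only on $m$, so that the first coefficient is at most $\xi^{1/2}$. For $r\le r'\le 1$ we have $\ell(r')\le\ell(r)(1+\log(r'/r))$. Iteration therefore yields
$$F(r)\le C\big(e_0r^{1/2}+(\varepsilon/r)^q+\ell(r)^q\big),\qquad e_0=F(1)+\delta.$$

Since $|D^2\tilde f|+|\tilde f_t|\le C/|x|\in L^p$, we have $e_0\le C$. If $\delta+\varepsilon+d(\mu_0;1)\to0$, then $f\to0$ smoothly away from $x=0$ by Lemma 2(b). So $e_0\to0$ by dominated convergence.

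Finally, let $r=|x|\in(R\varepsilon,\frac12]$. Then $\tilde f=f$ on the backward cylinder of radius $r/2$ about $(x,0)$. By Poincaré's inequality, $f$ is there within $CrF(2r)$ of an affine function, in averaged $L^p$ norm. Schauder estimates give $r|D^2f(x,0)|\le C(F(2r)+\delta r)$, which proves (iii). ∎

The decisive point is that $q>m-2$. This makes $\int_0^1\ell(r)^q\,dr/r=C\delta^{1/4}$ finite. So if $\delta+\varepsilon+d(\mu_0;1)\to0$, integrating (iii) gives
$$|Df_j|\le o(1)+C(\varepsilon/|x|)^q,\qquad|f_j|\le o(1)|x|+C\varepsilon\qquad(R\varepsilon<|x|\le1,\ t=0).\tag{7}$$

**Corollary 5.** *If Proposition 4 applies with $\varepsilon=0$, then Theorem A(a)–(c) hold at $(0,0)$, with $P$ replaced by a nearby special Lagrangian union of planes $P'$.*

*Proof.* By (iii), each $f_j(\cdot,0)$ is $C^1$ at the origin. Let $P'$ be the union of the tangent planes there. By (i), $\theta$ has a limit at $(0,0)$, and (i) and (ii) give (b).

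After a fixed linear change of coordinates and of phase, every blow-up sequence consists of $\delta_i$-flows with $\delta_i\to0$. Their final measures converge to $P'$. Lemma 2(b) now gives (a).

If $k=1$, the flow is smooth by Lemma 2. If $k\ge2$, Lemma 3 joins two sheets by a path of length at most $C\varrho(t)$. The tangent plane turns by a definite angle along this path, which gives (c). ∎

## 4. Proof of Theorem A

**Parts (a)–(c).** Normalize $\theta_0=0$, and let $L^i$ be the given rescalings. The angle is bounded by the maximum principle. So (1), with large radius, shows that $\theta\to0$ uniformly on each $Q_r$. Thus the $L^i$ are rational $\delta_i$-flows with $\delta_i\to0$. By Lemma 2(b) they converge to $P$, smoothly away from the origin, up to time $0$.

Hence the components of $L^i_t\cap B_{10}$ move as separate flows on $Q_{10}$. None is closed, since $\operatorname{Re}\Omega$ is exact in the ball. Each meets $B_1$ in a connected set. After passing to a subsequence, each converges to a fixed sub-union of $P$.

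Let $\varepsilon_i\ge0$ be least such that every component satisfies (2) relative to its own sub-union. Then $\varepsilon_i\to0$. Suppose $\varepsilon_i>0$ for all large $i$. Then some component has $d=\eta_0$ at scale $\varepsilon_i$.

Magnify by $1/\varepsilon_i$ and pass to a limit. The limit is a tangent flow of $L$, and it is static by Lemma 2(b), so it is a cone. By (7) it is asymptotic to $P$, so it equals $P$. The convergence is smooth away from $0$, so each component converges to its own sub-union. This contradicts $d=\eta_0$.

So $\varepsilon_i=0$ for some large $i$, and Corollary 5 applies to each component. The resulting unique tangent flow must be $P$.

**Part (d).** Only this step uses the following classification. *A special Lagrangian integral cycle in $\mathbb C^m$, whose tangent cone at infinity is a multiplicity-one transverse pair of planes, is a translate of that pair or of a Lawlor neck asymptotic to it.* For Lawlor pairs this is due to Li and Wang (see [CQZ, Theorem 2.12]). For the other pairs it is [CQZ, Theorem 1.2].

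Since the curvature is unbounded, the two sheets lie in one component. Given $t_i\uparrow T$, magnify about $(x_0,t_i)$ by $(T-t_i)^{-1/2}$. We get $\delta_i$-flows with $\delta_i\to0$, smooth at time $0$, and with $\mu_0^i\to P$ by (a).

Choose $x_i\in \overline{B_1}$ and the least possible $\varepsilon_i$ such that $d(\mu^i_0;x_i,s)\le\eta_0$ for $\varepsilon_i<s\le1$. Then $\varepsilon_i\to0$ and $x_i\to0$. Also $\varepsilon_i>0$, since otherwise (G) would split the smooth connected slice into two discs.

By (7), $\varepsilon_i^{-1}(L^i_0-x_i)$ subconverges to a special Lagrangian cycle asymptotic to $P$. Suppose this limit were a translate $x'+P$. Then the centre $x_i+\varepsilon_ix'$ would be admissible with $\varepsilon_i/2$: use the convergence for bounded $s/\varepsilon_i$, and (7) for large $s/\varepsilon_i$. This contradicts minimality.

So the limit is a Lawlor neck, and the convergence is smooth by Lemma 2(b). This neck is unique up to translation and dilation, and the sequence $t_i$ was arbitrary. The bound on $\varepsilon(t)+|x(t)-x_0|$ follows from (b). ∎

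## 5. Necks persist until they pinch

We recall the examples of [La, JLT]; see also [IJS, §3]. For $\alpha\ge0$ and $a\in(0,\infty)^m$ put
$$W(y)=\frac{e^{\alpha y^2}\prod_j(1+a_jy^2)-1}{y^2},\qquad\psi_j(y)=\int_{-\infty}^y\frac{a_j\,du}{(1+a_ju^2)\sqrt{W(u)}},$$
$$\Lambda^{\alpha,a}=\Big\{\big(e^{i\psi_j(y)}(a_j^{-1}+y^2)^{1/2}u_j\big)_{j=1}^m:\ y\in\mathbb R,\ u\in S^{m-1}\Big\}.$$
This is an embedded Lagrangian asymptotic to $\mathbb R^m\cup\Pi_\phi$, where $\phi_j=\psi_j(\infty)$. It is a special Lagrangian Lawlor neck if $\alpha=0$, and an expander if $\alpha>0$. Scaling $(\alpha,a)$ dilates it. Modulo scaling, the map $(\alpha,a)\mapsto\phi$ is a bijection from $\{\alpha=0\}$ to $\{\sum\phi_j=\pi\}$, and from $\{\alpha>0\}$ to $\{\sum\phi_j<\pi\}$.

Fix a Lawlor pair $P$ and its neck $\Lambda=\Lambda^{0,a}$. We use [IJS, Theorem 1.1]: *a properly embedded exact special Lagrangian, asymptotically conical to $P$ at a rate less than $2$, is a translate of a dilate of $\Lambda$.*

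**Definition.** $L$ is an *$\eta$-neck in $B_r$*, with centre $x$ and size $\varepsilon>0$, if $|x|,\varepsilon\le\eta r$ and there is a normal field $v$ on $(x+\varepsilon\Lambda)\cap\overline{B_{2r}}$ such that
$$|v(y)|\le\eta|y-x|,\qquad|\nabla v|\le\eta,$$
and the graph of $v$ lies in $L$ and contains $L\cap B_r$.

For $\eta_2$ small, an $\eta_2$-neck has the following properties.

- **(N1)** Its area ratios are at most $1+\eta_1$ in balls $B_s(y)\subset B_r$ with $s\le c(\varepsilon+|y-x|)$. So if a sequence of necks converges to a measure with a point of density $2$, the centres tend to that point and the sizes tend to $0$.
- **(N2)** For $C\varepsilon\le s\le r/4$, the set $L\cap B_s(x)$ is connected and $d(\mu;x,s)\le\eta_0$.
- **(N3)** $L\cap B_r$ is exact, since $S^{m-1}\times\mathbb R$ is simply connected. Also $\sup|A|\ge c/\varepsilon$.

By (N2), (N3) and Proposition 4(i), we obtain the following.

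**(J)** Consider $\delta_0$-flows of $\eta_2$-necks in a fixed ball, on a fixed time interval ending at $t$. Suppose that at time $t$ the centres tend to $x$ and the sizes tend to $0$. Then
$$\lim_{r\to0}\limsup_{i}\operatorname{osc}_{L_t^i\cap B_r(x)}\theta=0.$$
In particular $L^i_t$ cannot converge to two sheets with different constant angles. (The convergence away from $x$ is smooth, by (N1) and Lemma 2(a).)

**Lemma 6.** *Let $L^i$ be exact $\delta_i$-flows on $Q_{20}$, smooth at time $0$, with $\delta_i\to0$ and $\mu^i_0\to P$. If the $L^i_0$ are $\eta_2$-necks in $B_4$, then they are $o(1)$-necks in $B_4$.*

*Proof.* By (N1), the centres $x_i$ and sizes $\varepsilon_i$ tend to $0$. By (N2), estimate (7) holds about $x_i$ with $\varepsilon=C\varepsilon_i$.

By (N1) and Lemma 2(b), $\varepsilon_i^{-1}(L^i_0-x_i)$ subconverges smoothly to a special Lagrangian graph over $\Lambda$. This limit is embedded and exact. By (7) its ends are graphs of bounded functions over $P$, so by elliptic estimates it is asymptotically conical of rate $1$. By [IJS] it equals $x'+\varepsilon'\Lambda$.

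Compare $L^i_0$ with $x_i+\varepsilon_i(x'+\varepsilon'\Lambda)$, and let $S$ be large. On $B_{S\varepsilon_i}(x_i)$ they are $o(1)$-close. Outside this ball, both are graphs over $x_i+P$ of scale-invariant $C^1$ norm at most $o(1)+C/S$, by (7) and Lemma 2(b). Now let $S\to\infty$. ∎

**Proposition 7.** *For each $\eta\in(0,\eta_2]$ there is $\delta>0$ with the following property. Let $L$ be a $\delta$-flow on $B_{10}\times[0,T)$ with $T\le1$. If $L_0$ is a $\delta$-neck in $B_4$, then every $L_t$ is an $\eta$-neck in $B_1$.*

Note that $\delta$ does not depend on the size of the neck.

*Proof.* Otherwise take counterexamples with $\delta_i\to0$, with initial centres $x_i$ and sizes $\varepsilon_i$. By continuity and (N3), there are $t_i>0$ such that the slices are $\eta$-necks for $t\le t_i$, but $L^i_{t_i}$ is not an $\eta/2$-neck. We first observe the following.

**(S)** Fix $c>0$. In the part of $B_3$ where $\varepsilon_i+|y-x_i|\ge c\sqrt{t_i}$, the slice $L^i_{t_i}$ is a graph over $x_i+\varepsilon_i\Lambda$ of weighted $C^1$ norm $o(1)$.

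To see this, magnify by $t_i^{-1/2}$ about any points of this region. Near the origin, the initial slices subconverge in $C^1$ to a smooth embedded, possibly empty, submanifold. By Lemma 2(b), the final slices converge smoothly to the same submanifold. This proves (S).

If $\varepsilon_i\ge c\sqrt{t_i}$ along a subsequence, (S) already gives a contradiction. Otherwise, magnify about $(x_i,t_i)$ by $40/\sqrt{t_i}$. The initial measures tend to $P$, and hence so do the final ones. By (N1) and (N3), Lemma 6 applies. Together with (S), it shows that $L^i_{t_i}$ is an $o(1)$-neck in $B_1$, again a contradiction. ∎

Fix $\eta_3\ll\eta_2$, and take $\delta_0\ll\eta_3$.

**Lemma 8.** *Suppose the slices of a $\delta_0$-flow are $\eta_3$-necks in $B_1$ for all $t<T$ near $T$. Then in $B_1$ the flow either extends smoothly to time $T$, or has exactly one singularity, which is a Lawlor neck pinch.*

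*Proof.* If the sizes do not tend to $0$, then (N1) and Lemma 2(a) give the extension.

Otherwise let $x_0$ be a limit point of the centres. The same argument gives smoothness away from $x_0$. By (N2), Proposition 4 applies at $(x_0,T)$, at a small scale, with $\varepsilon=0$. Corollary 5 gives properties (a)–(c).

The tangent flow $P'$ is special Lagrangian and $O(\eta_3)$-close to $P$, so it is a Lawlor pair after normalizing the phase. The slices are $\eta_2$-necks relative to $P'$. For any $t_i\uparrow T$, magnify about $(x_0,t_i)$ by $(T-t_i)^{-1/2}$ and apply Lemma 6 with $P'$. Together with (b), this gives (d). ∎

## 6. Proof of Theorem B

**The gluing.** Use a Darboux chart that is standard at the double point. Near $0$, the sheets of $N$ are graphs of $du_j$ over $P_j$, with $u_j(0)=0$, $du_j(0)=0$ and $|D^2u_j|\le C|\phi'-\phi|$. The ends of $\varepsilon\Lambda$ have potentials $O(\varepsilon^m|x|^{2-m})$.

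Define $N^\varepsilon$ by interpolating between these potentials on $S\varepsilon\le|x|\le2S\varepsilon$. Let $\delta\le\delta_0$ be given by Proposition 7 for $\eta_3$. Fix $S$ large and $|\phi'-\phi|$ small. Then, whenever $\varepsilon\ll r\ll1$, $N^\varepsilon$ is a $\delta/2$-neck in $B_r$ and satisfies $|\theta|\le\delta/2$ there.

Let $\varepsilon_i\to0$, and let $L^i_0$ be $o(1)$-close to $N^{\varepsilon_i}$ in $C^1$ at scale $\varepsilon_i$. It suffices to prove the conclusion for large $i$. Let $T_i$ be the first singular time, and put $r_i=\sqrt{\varepsilon_i}$.

Magnify by $1/r_i$. On each fixed ball, for $t<\min\{1,T_i/r_i^2\}$, the flows are eventually $\delta$-flows. The area bound follows from local monotonicity. The bound on $\theta$ follows from the maximum principle, with a small multiple of $\operatorname{dist}^2+Ct$ as barrier. So the slices are $\eta_3$-necks in $B_1$.

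**Claim: $T_i/r_i^2\to0$.** Suppose instead that $T_i/r_i^2>c$ along a subsequence, where $0<c<1$. The initial slices converge to the oriented pair $P^\vartheta=\mathbb R^m\cup(-\Pi_{\phi'})$. Since $\sum\phi_j'\ge\pi$, Nance's theorem [Na] gives a constant $m$-form of comass one that calibrates both planes.

Work on a fixed ball $B_\rho$. Multiplying this form by $1-o(1)$ gives a closed form $\Psi$ of comass at most one for the rescaled metric. Put $e=1-\Psi(TL)\in[0,2]$. Rotating one tangent vector toward a normal vector and using the comass bound shows that $|(\iota_H\Psi)|_L|\le C|H|\sqrt e$. Hence, for a cutoff $\chi\ge0$,
$$\begin{aligned}\frac d{dt}\int\chi e&=-\int\chi|H|^2+\int e\,d\chi(H)+\int d\chi\wedge\iota_H\Psi\\&\le-\frac12\int\chi|H|^2+C\int\frac{|d\chi|^2}\chi e.\end{aligned}$$

Take $\chi=(\exp(-|x|)-\exp(-\rho))_+^2$, so that $|d\chi|^2/\chi\le C\chi+C\exp(-2\rho)$. Initially $\int\chi e\to0$. Gronwall's inequality gives
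$$\limsup_i\int_0^c\!\!\int\chi|H|^2\le C\rho^m\exp(-2\rho).$$
Letting $\rho\to\infty$, the dissipation tends to $0$ on compact sets. By Lemma 1, $\mu_c^i\to P^\vartheta$. The two planes have angles $0$ and $\vartheta\ne0$, which contradicts (N1) and (J). This proves the claim.

**No other singularities.** Return to the original scale. Outside $B_{r_i/4}$, each local sheet of $L^i_0$ is a graph of slope $o(1)$ over balls of radius $cr_i$. Since $T_i=o(r_i^2)$, White's theorem gives $t|A|^2=o(1)$ near $\partial B_{r_i/2}$, where the two sheets are disjoint.

On the part outside $B_{r_i/2}$, suppose $t|A|^2\le1$ up to some time. Until then points move by $o(r_i)$, so each local sheet is a proper flow in its own ball. White's theorem then improves the bound to $t|A|^2=o(1)$. By continuity the bound holds up to $T_i$. So all singularities lie in $B_{r_i}$, and Lemma 8 applies.

**Existence of $N$.** Take two Whitney spheres in a Darboux ball. Place them so that each passes once through the origin, with the required tangent planes. They are simply connected, hence graded. Changing gradings and orientations makes their angles at the origin $0$ and $\vartheta$. ∎

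## 7. Proof of Theorem C

Choose a Darboux chart at the double point in which $N_j=P_j$ and $(J_0,\Omega_0)$ is standard at $0$. Scale $X$ so that the chart contains $B_{20}$ and the structure there is $\delta_0/2$-close to standard.

An *$\eta$-sum* is a closed Lagrangian that is an $\eta$-neck in $B_1$ and, outside $B_{1/2}$, is a normal graph over $N=N_1\cup N_2$ of $C^1$ norm at most $\eta$.

As $\delta\to0$ and $(J,\Omega)\to(J_0,\Omega_0)$, the angle of a $\delta$-sum tends to $0$ uniformly. By the maximum principle this persists along the flow. Monotonicity and the volume bound give a uniform area-ratio constant $E$.

### Two conserved quantities

**Flux.** In a Weinstein neighbourhood of $N_j$, an $\eta$-sum is the graph of a closed $1$-form over $N_j\setminus B_1$. Its class in $H^1(N_j\setminus B_1)=H^1(N_j)$ is the *flux*. A graded flow preserves it.

Two special Lagrangians that are $C^1$-small graphs over $N_j$ with the same flux coincide. Indeed, they are homologous and so have the same phase. Their $1$-forms differ by $du$, where $u$ solves a linear elliptic equation with no zeroth-order term. Hence $u$ is constant.

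**Periods.** The waist $\{y=0\}$ of $\Lambda$ bounds a solid ellipsoid in $\Pi_{\phi/2}$. The integral of the standard $\Omega$ over it is $iv_0$, where $v_0>0$ is its volume.

Cut an $\eta$-sum of size $\varepsilon$ along its waist, and let $L^1$ be the half along $N_1$. Capping $L^1$ by the correspondingly perturbed ellipsoid gives a cycle homologous to $N_1$. Hence
$$Z_1=\int_{L^1}\Omega+\big(iv_0+O(\eta+\delta_0)\big)\varepsilon^m.$$
With $\bar\theta=\arg(Z_1+Z_2)$, it follows that
$$\tfrac12v_0\varepsilon^m\le\operatorname{Im}(e^{-i\bar\theta}Z_1)-\int_{L^1}\sin(\theta-\bar\theta)\,d\mu\le2v_0\varepsilon^m.\tag{8}$$

### The flow stays near $N$

**Proposition 9.** *Given small $\eta>0$, suppose $\delta$ is small enough and $(J,\Omega)$ is close enough to $(J_0,\Omega_0)$. Then the flow of a $\delta$-sum consists of $\eta$-sums for as long as it is smooth.*

*Proof.* Take counterexamples with $\delta_i\to0$ and structures tending to $(J_0,\Omega_0)$. There are times $t_i>0$ up to which the slices are $\eta$-sums, such that $L^i_{t_i}$ is not an $\eta/2$-sum.

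By (8), the sizes at time $t_i$ tend to $0$. So $L^i_{t_i}$ subconverges to a union of two Lipschitz graphs over $N_1$ and $N_2$, of slope $O(\eta)$. Since $\theta\to0$, these are calibrated cycles and the area measures converge. By Allard's theorem they are smooth. Their fluxes vanish, so the limit is $N$.

Suppose $t_i\to0$. Choose $r_i\to0$ so slowly that $t_i<r_i^2$ and $L_0^i$ is an $o(1)$-neck in $B_{4r_i}$. Apply Proposition 7 in $B_{r_i}$, and the argument for (S) outside $B_{r_i/2}$.

Suppose instead that $t_i\ge c>0$. By Lemma 2(b), $L^i_{t_i}\to N$ smoothly away from the double point. Apply Lemma 6 at a scale $r_i$ that tends to $0$ sufficiently slowly.

In both cases $L^i_{t_i}$ is an $o(1)$-sum, a contradiction. ∎

Fix a small $\eta\le\eta_3$. Let $T$ be the maximal time of smooth existence, and let $\varepsilon(t)$ be the neck size.

### The three cases

**Case 1: $T=\infty$ and $\limsup\varepsilon(t)>0$.** Choose $t_i\to\infty$ with $\varepsilon(t_i)\ge c$. Lemma 2(a) gives uniform estimates on $[t_i-c',t_i]$. Since $\int_0^\infty\!\int|H|^2<\infty$, the slices $L_{t_i}$ subconverge smoothly to a connected special Lagrangian.

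The maximum principle then gives $\theta\to\bar\theta$ uniformly as $t\to\infty$. By (8), $\operatorname{Im}(e^{-i\bar\theta}Z_1)>0$, which means $\theta_1>\theta_2$. By (8) again, $\liminf\varepsilon(t)>0$.

So the geometry is uniformly bounded. The parabolic Harnack inequality makes $\operatorname{osc}\theta$ decay exponentially. By interior estimates, so do $H$ and its derivatives. This is alternative 1.

The same arguments with the neck omitted give the following. A Lagrangian sufficiently $C^1$-close to $N_j$ flows for all time, stays $C^1$-close, and satisfies $|A|\le C/\min\{1,\sqrt t\}$. It converges exponentially to the special Lagrangian with its flux. In particular $N_j'$ exists. By mollifying the closed $1$-form and passing to a limit, we get such a flow from $C^1$ initial data too. We take $\eta$ small enough for this to apply to graphs of $C^1$ norm $O(\eta)$.

**Case 2: $T=\infty$ and $\varepsilon(t)\to0$.** Along any $t_i\to\infty$ the slices subconverge, smoothly away from one point, to two graphs with $H=0$. Each has constant angle, so it is a calibrated cycle and is smooth by Allard's theorem. By conservation of flux they are $N_1'$ and $N_2'$. Their angles are $\theta_1$ and $\theta_2$, and (J) forces $\theta_1=\theta_2$. This is alternative 2.

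**Case 3: $T<\infty$.** By Lemmas 2(a) and 8, there is exactly one singularity, and it is a Lawlor neck pinch. So $L_T=L^1_T\cup L^2_T$, where $L^j_T$ is a $C^1$ graph over $N_j$ of norm $O(\eta)$. These flow to $N_j'$, as just shown. This is alternative 3.

### Proof of (a)

In cases 2 and 3 the flow is not static. So the volume strictly decreases. By the strong maximum principle, $\sup\theta$ strictly decreases and $\inf\theta$ strictly increases.

The limit as $t\to T$ consists of two cycles with periods $Z_1$ and $Z_2$. Therefore $\operatorname{Vol}(L_0)>|Z_1|+|Z_2|$, and both $\theta_j$ lie in $(\inf_{L_0}\theta,\sup_{L_0}\theta)$. Either hypothesis of (a) excludes this.

### Proof of (b)

We use the main theorem of [G] in the following form. Suppose two closed embedded Lagrangians meet at one transverse point, and their tangent planes there are the asymptotic planes of an expander $\mathcal E$. Then there is a smooth flow for small $t>0$ starting from their union. It is asymptotic, in scale-invariant $C^1$, to $\sqrt{2t}\,\mathcal E$ near the point, and to the initial sheets at distances $\gg\sqrt t$.

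Let $\delta_1$ be a constant for which the three cases have been proved. By compactness and uniqueness, $N_j'\to N_j$ smoothly as $\delta\to0$ and $(J,\Omega)\to(J_0,\Omega_0)$. At late times, the angles at the double point of the two components are therefore close to $\phi$. Their sum tends to $\pi+\theta_2-\theta_1<\pi$, so an expander exists.

By invariance of domain, this expander is a dilate of some $\Lambda^{\alpha,a'}$ with $(\alpha,a')$ near $(0,a)$. The formulas of §5 give $|\psi_j'|\le C(1+|y|)^{-m-1}$ uniformly. So $\Lambda^{\alpha,a'}$ is close to $\Lambda$ in the weighted $C^1$ norm. Hence, after shrinking $\delta$ and the neighbourhood of $(J_0,\Omega_0)$, Ghosh's flow consists of $\delta_1$-sums at small positive times. Since $\theta_1>\theta_2$, we need only exclude a second pinch.

Suppose that, for opening times tending to infinity, the new flows $L^i$ pinch after a further time $T_i$. Their initial data converge smoothly, sheet by sheet, to $N_1'\cup N_2'$. After passing to a subsequence there are two possibilities.

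*First, $T_i\ge c>0$.* The initial volumes tend to $|Z_1|+|Z_2|$, and the volume at the pinch is at least this number. So the total dissipation tends to $0$. By Lemma 1, $L^i_{c/2}\to N_1'\cup N_2'$. This contradicts (N1) and (J).

*Second, $T_i\to0$.* Magnify by $T_i^{-1/2}$ about the pinch point. The Gaussian density there is $2$. The initial measures subconverge to a union of at most two affine planes, whose Gaussian area is at most $2$.

So equality holds in Huisken's formula in the limit. The limit flow is therefore self-shrinking, and it starts from two planes through the origin. Hence it is static. These planes are the tangent planes of $N_1'$ and $N_2'$ at their intersection, and their angles differ. This contradicts (N1) and (J) at rescaled time $\frac12$.

Finally, the flow out of $N_1'\cup N_2'$ itself has volume less than $|Z_1|+|Z_2|$ at positive times, so (a) applies to it. ∎

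**Example.** Let $X=\prod_j\mathbb C/(\mathbb Z+e^{i\phi_j}\mathbb Z)$ with $\sum\phi_j=\pi$, and let $N_1,N_2$ be the images of $\mathbb R^m$ and $\Pi_\phi$. Varying the flat complex structure of one factor gives either sign of $\theta_1-\theta_2$. On the unstable side, Theorem C yields an open set of embedded Lagrangians, with arbitrarily small angle oscillation, that pinch in finite time.
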